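\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gd}{gd}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\mbZ}{\mathbb Z}
\newcommand{\mbM}{\mathbb M}
\newcommand{\mbD}{\mathbb D}
\newcommand{\mcB}{\mathcal B}
\newcommand{\mcF}{\mathcal F}
\newcommand{\mcG}{\mathcal G}
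\newcommand{\mcL}{\mathcal L}
\newcommand{\mcM}{\mathcal M}
\newcommand{\mcO}{\mathcal O}
\newcommand{\mcP}{\mathcal P}
\newcommand{\mcR}{\mathcal R}
\newcommand{\mcY}{\mathcal Y}
\newcommand{\mfa}{\mathfrak a}
\newcommand{\mfm}{\mathfrak m}
\newcommand{\mfp}{\mathfrak p}
\newcommand{\mfq}{\mathfrak q}
\newcommand{\bfF}{\mathbf F}
\newcommand{\bfT}{\mathbf T}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\lr}{\longrightarrow}

\title{Flatness of unitary wedge models at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine when the wedge local model of a ramified unitary group at self-dual level is flat. For odd $p$ it is flat in every signature, which is Pappas's conjecture. For $p=2$ and indefinite signature, it is flat exactly when the lattice has a vector of unit length. We also prove that the corresponding moduli stack of principally polarized abelian schemes is flat and Cohen--Macaulay for every imaginary quadratic field and every signature, with no exception at $2$. The proofs treat the symmetric form as a variable and rest on one perfect ideal defined over $\mbZ$.
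\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
Rapoport and Zink \cite{RZ96} defined integral models of PEL Shimura varieties as moduli spaces of abelian schemes, together with local models that describe their singularities. For unitary groups at a ramified prime, Pappas \cite{Pap00} found that these models need not be flat. He added the wedge condition and conjectured that it restores flatness at self-dual level when $p$ is odd. He proved this in signature $(n-1,1)$.

For odd $p$, Smithling \cite{Smi11,Smi14} proved topological flatness, and Trentin \cite{Tre} treated signature $(4,2)$. Recently Luo \cite{Luo} proved the conjecture for signatures $(r,s)$ with $r>s$ and $p\geq 2s-1$. See \cite{PR09} for other parahoric levels and \cite{BH25} for splitting models.

Less is known when $2$ ramifies. The moduli problem still makes sense, and Kudla and Rapoport \cite{KR14} use it for an arbitrary imaginary quadratic field. However, their flatness statement \cite[Theorem 2.5]{KR14} requires odd discriminant even in signature $(n-1,1)$. Kirch \cite{Kir} studied a refined $2$-adic moduli problem in signature $(1,1)$, and Yang \cite{Yan} studied $2$-adic local models at special parahoric level in odd dimension. In this paper we decide the flatness of the wedge models at all primes and in all signatures.

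\subsection{Main result}
Let $F/F_0$ be a ramified quadratic extension of $p$-adic fields, where $p$ is any prime. Let $(\Lambda,\phi)$ be a self-dual hermitian $O_F$-lattice of rank $n=r+s$. We call $\Lambda$ \emph{even} if $\phi(x,x)$ is never a unit. The reduction of $\phi$ is then a nondegenerate form which is both symmetric and alternating. So even lattices exist only when $p=2$ and $n$ is even.

Let $\mbM^\wedge_{(r,s)}$ be the wedge local model of $\Lambda$ (Definition \ref{def:LM}), and let $\mbM^{\loc}_{(r,s)}$ be the closure of its generic fiber. Conjugation exchanges $r$ and $s$, so we assume $r\geq s$. If $s=0$, both schemes are $\Spec O_F$.

\begin{theorem}[Theorem \ref{thm:LM}]\label{thm:A}
Let $r\geq s\geq 1$. The equality
$$
\mbM^{\loc}_{(r,s)}=\mbM^{\wedge}_{(r,s)}
$$
holds if and only if $\Lambda$ is not even. In that case $\mbM^\wedge_{(r,s)}$ is Cohen--Macaulay, and its special fiber is geometrically reduced if and only if $p\neq 2$.
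\end{theorem}

Thus the hypotheses $p\geq 2s-1$ and $r\neq s$ of \cite[Theorem 1.1]{Luo} can be dropped, and $p\neq2$ can be replaced by a necessary and sufficient condition.

For abelian schemes there is no exceptional case. Let $\bfF$ be an imaginary quadratic field. Let $\mcM_{(r,s)}$ be the stack of principally polarized abelian schemes with an $O_\bfF$-action satisfying the Kottwitz and wedge conditions (\S\ref{sec:stack}).

\begin{theorem}[Theorem \ref{thm:stack}]\label{thm:B}
For every $\bfF$ and every $(r,s)$, the stack $\mcM_{(r,s)}$ is Cohen--Macaulay and flat over $\Spec O_\bfF$, of pure relative dimension $rs$. If $rs\neq 0$, its fiber at a ramified prime is reduced if and only if the prime is odd.
\end{theorem}

Both theorems come from one result in commutative algebra. For a square matrix $X$, let $\sigma_i(X)=\tr(\bigwedge^iX)$, and let $I_t(X)$ be the ideal of $t\times t$ minors. Let $B$ and $Y$ be generic symmetric $n\times n$ matrices and let $d$ be one more variable. Put $P=\mbZ[d,B,Y]$ and
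\begin{equation}\label{equ:J}
J=\Bigl((YBY-dY)_{ab},\ \ \sigma_i(YB)-\tbinom{s}{i}d^i\ \ (1\leq i\leq n),\ \ I_{s+1}(Y)\Bigr)\subset P.
\end{equation}
Throughout the paper we write
$$
\nu=n(n+1)/2,\qquad c=\nu-rs.
$$

\begin{theorem}[Theorem \ref{thm:universal}]\label{thm:C}
The ring $P/J$ is a domain and is free over $\mbZ[d]$. The ideal generated by $J$ in $P[1/\det B]$ is perfect of grade $c$.
\end{theorem}

Setting $B=1$ and $d=0$ gives the ideal of the variety of square-zero symmetric matrices of rank at most $s$, in every characteristic other than $2$. We deduce that the shorter list of generators in \cite[Theorem 1.2]{Luo} suffices exactly when $p=0$ or $p>s$ (Corollary \ref{cor:equations}).

\subsection{Proof idea}
In characteristic $2$, the subspaces isotropic for a fixed form $B$ are parameterized by a scheme which is either nonreduced or too large. If $B$ varies, the pairs consisting of a form and an isotropic subspace make up a vector bundle over the Grassmannian. We therefore prove everything for variable $B$ and specialize at the end, using generic perfection.

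To see that the ideal is prime modulo $(p,d)$, we write $Y=MCM^t$ with $C$ symmetric of size $s$. This presents our scheme as a quotient by $\GL_s$ of the complete intersection $M^tBM=0$. The bar resolution and a first fundamental theorem then give the equations. The Cohen--Macaulay property comes from a Kempf collapsing and its Koszul complex. The terms of this complex need not have good filtrations in small characteristic, but the $j$-th term has good filtration dimension less than $j$, and this is enough.

After that, flatness reduces to the inequality $\dim\leq rs$ for the special fiber. For the local model this is a count of isotropic subspaces, and it fails for even lattices. Even Dieudonn\'e modules do occur in $\mcM_{(r,s)}$, for instance at ordinary points when $r=s$. So Theorem \ref{thm:B} does not follow from Theorem \ref{thm:A}. We obtain the missing conditions from a second order calculation with the Verschiebung.

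\begin{remark}
The Koszul complex on the ordinary Grassmannian, and the bound on its weights, are taken from \cite[\S2]{Luo}. Luo also announces, without details, a proof of Pappas's conjecture by invariant theory \cite[Remark 1.4]{Luo}. Presenting orbit closures as quotients of complete intersections is the method of Kraft and Procesi \cite{KP79}, which Donkin \cite{Don90} combined with good filtrations. L\H{o}rincz \cite{Lor} applied good filtrations and generic perfection to the map $M\mapsto M^tBM$ for fixed $B$ and $p\neq 2$. Section \ref{sec:invariants} follows Donkin's method of passing to large dimension \cite{Don92}; compare Zubkov \cite{Zub05}. The analogous equations without a form were studied by Strickland \cite{Str87}.
\end{remark}

\begin{remark}
We do not give equations for $\mbM^{\loc}_{(r,s)}$ when $\Lambda$ is even, and we prove Theorem \ref{thm:B} only for imaginary quadratic fields.
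\end{remark}

\section{Good filtrations and Grassmannians}
In \S\S2--4, $k$ is an algebraically closed field of any characteristic $p\geq0$. Put $E=k^s$ and $G=\GL(E)$. In this section we only assume $0\leq s<n$.

\subsection{Modular representations}
For a dominant weight $\lambda\in\mbZ^s$, let $\nabla_\lambda=S_\lambda(E)$ be the induced module of highest weight $\lambda$. A finite dimensional $G$-module is \emph{good} if it has a filtration with quotients of the form $\nabla_\lambda$. We write $\gd(L)\leq a$ if $H^i(G,L\otimes\nabla_\lambda)=0$ for all $i>a$ and all $\lambda$. For graded modules these notions apply to each graded piece.

\begin{lemma}\label{lem:good}
\begin{enumerate}
\item A module $L$ is good if and only if $\gd(L)\leq0$.
\item A tensor product of good modules is good.
\item If $L$ is good, then $\dim L^G$ is the multiplicity of $\nabla_0$ in $L$. It depends only on the formal character of $L$, and not on $k$.
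\item The modules $\Sym(\Sym^2E)$ and $\Sym(\Sym^2E^\vee)$ are good.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1)--(3) see \cite[II.4.13, II.4.16, II.4.21]{Jan03}. For (4), which includes $p=2$, see \cite[\S3]{Bof91}.
\end{proof}

By (1), the quotient of a good module by a good submodule is good. Moreover, a short exact sequence with good first term stays exact after taking invariants.

Let $D$ be the matrix of the generic symmetric bilinear form on $E$. Then $k[D]=\Sym(\Sym^2E)$. Let $\mfa\subset k[D]$ be the ideal generated by the entries of $D$.

\begin{lemma}\label{lem:bar}
\begin{enumerate}
\item If $L$ is good and $j\geq1$, then $\gd(\bigwedge^j(\Sym^2E)\otimes L)\leq j-1$.
\item Let $\bfT$ be a good, nonnegatively graded commutative $G$-algebra. Let $k[D]\to\bfT$ be an equivariant homomorphism sending the variables to a regular sequence of homogeneous elements of the same positive degree. Then $\bfT/\mfa\bfT$ is good, and the sequence
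$$
(\bfT\otimes\mfa)^G\lr\bfT^G\lr(\bfT/\mfa\bfT)^G\lr0
$$
is exact.
\end{enumerate}
\end{lemma}
\begin{proof}
The normalized bar complex computes $\Tor^{k[D]}_i(k,k)=\bigwedge^i(\Sym^2E)$, which lies in degree $i$. Its part of degree $j$ therefore gives an exact sequence
$$
0\lr\textstyle\bigwedge^j(\Sym^2E)\lr(\mfa^{\otimes j})_j\lr(\mfa^{\otimes(j-1)})_j\lr\cdots\lr\mfa_j\lr0.
$$
The last $j$ terms are good, and remain so after tensoring with $L$. This proves (1).

In (2) we have $\Tor_i^{k[D]}(\bfT,k)=0$ for $i>0$. Hence the bar complex
$$
\cdots\lr\bfT\otimes\mfa^{\otimes2}\lr\bfT\otimes\mfa\lr\bfT\lr\bfT/\mfa\bfT\lr0
$$
is exact. It is finite in each degree, and the modules $\bfT\otimes\mfa^{\otimes i}$ are good. By induction from the left, the image of every differential is good. Both assertions follow.
\end{proof}

\subsection{A vanishing theorem}
Let $\Gr=\Gr(s,k^n)$, with tautological subbundle $\mcR$. The frame bundle of $\mcR$ is a $G$-torsor. It defines an exact tensor functor $L\mapsto L(\mcR)$ from $G$-modules to vector bundles, with $E(\mcR)=\mcR$.

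\begin{proposition}\label{prop:window}
Let $L$ be a finite dimensional $G$-module with $\gd(L)\leq a$, where $a\geq0$. Suppose that all coordinates of all weights of $L$ are at most $n-s$. Then $H^i(\Gr,L(\mcR))=0$ for $i>a$.
\end{proposition}
\begin{proof}
Suppose first that $a=0$; compare \cite[Theorem 2.7]{Luo}. We may assume $L=\nabla_\lambda$ with $\lambda_1\leq n-s$. If $\lambda_1\leq0$, we apply Kempf's vanishing theorem. In general, $L(\mcR)$ is the derived direct image of the line bundle
$$
\bigotimes_{j=1}^s(\mcR_j/\mcR_{j-1})^{\otimes\lambda_{s+1-j}}
$$
on the variety of flags $\mcR_1\subset\cdots\subset\mcR_s$ in $k^n$. Forgetting $\mcR_s$ is a $\mathbb P^{n-s}$-bundle, and the line bundle restricts to $\mcO(-\lambda_1)$ on its fibers. So all cohomology vanishes if $1\leq\lambda_1\leq n-s$.

Now let $a>0$. The weights of $L\otimes(\det E)^{-(n-s)}$ have nonpositive coordinates, so it is a polynomial representation in $E^\vee$ \cite[II.A.3]{Jan03}. Its matrix coefficients embed it in a finite sum of graded pieces of $\Sym((E^\vee)^{\oplus s})$. Twisting back, we embed $L$ in a good module $L'$ satisfying the same bound on weights. Then $\gd(L'/L)\leq a-1$, and we conclude by induction.
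\end{proof}

\subsection{Symmetric determinantal varieties}
Let $M$ be a generic $n\times s$ matrix and let $C$ be a generic symmetric $s\times s$ matrix. The group $G$ acts by
$$
g\cdot(M,C,D)=(Mg^{-1},\ gCg^t,\ g^{-t}Dg^{-1}).
$$
Thus $k[M]=\Sym(E^{\oplus n})$ and $k[C]=\Sym(\Sym^2E^\vee)$ are good. We prove the next theorem in \S\ref{sec:invariants}, using only Lemma \ref{lem:good}.

\begin{theorem}\label{thm:FFT}
The algebra $k[M,C,D]^G$ is generated by the $\sigma_i(CD)$, $i\geq1$, and the entries of the matrices $MC(DC)^jM^t$, $j\geq0$.
\end{theorem}

Let $\mcY_s=\Spec_{\Gr}\Sym(\Sym^2\mcR^\vee)$. Its points are the pairs $(R,Y)$, where $R\in\Gr$ and $Y$ is a symmetric matrix with image in $R$. Equivalently, $Y$ is a symmetric tensor in $R\otimes R$.

\begin{proposition}\label{prop:determinantal}
The substitution $Y=MCM^t$ gives isomorphisms
$$
k[Y]/I_{s+1}(Y)\simeq k[M,C]^G\simeq H^0(\mcY_s,\mcO).
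$$
Moreover, $H^i(\mcY_s,\mcO)=0$ for $i>0$.
\end{proposition}
\begin{proof}
The map $k[Y]\to k[M,C]^G$ is surjective by the part of Theorem \ref{thm:FFT} of degree zero in $D$. Its kernel is the ideal of the variety of symmetric matrices of rank at most $s$. This ideal is $I_{s+1}(Y)$ in every characteristic \cite{Kut74,dCP76}. The pairs $(M,C)$ with $M$ injective form a $G$-torsor over $\mcY_s$, and their complement has codimension at least $2$. This gives the second isomorphism. The vanishing follows from Proposition \ref{prop:window}.
\end{proof}

\section{The universal orbit closure}
From now on $n=r+s$ with $r\geq s\geq0$. In this section we study the ideal $J$ of \eqref{equ:J}. Put
$$
\ov A_s=P/(J,d)\otimes k=k[B,Y]/\bigl(YBY,\ \sigma_i(YB),\ I_{s+1}(Y)\bigr),\qquad A_s=\ov A_s[1/\det B].
$$

\subsection{Defining equations}
A symmetric matrix $Y$ of rank $i$ amounts to its image $R$ together with a nondegenerate symmetric tensor in $R\otimes R$. For such a matrix,
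\begin{equation}\label{equ:isotropic}
YBY=0\iff B|_R=0,
\end{equation}
and these conditions imply $\sigma_j(YB)=0$ for all $j\geq1$. To see this, write $Y=MCM^t$, where the columns of $M$ are a basis of $R$ and $C$ is invertible, and use $\sigma_j(YB)=\sigma_j(CM^tBM)$. The same applies over any ring in which $I_{i+1}(Y)=0$ and $I_i(Y)=(1)$.

\begin{proposition}\label{prop:domain}
The ring $\ov A_s$ is a domain of dimension $\nu+rs$. Its Hilbert function, for the degrees in $B$ and in $Y$, does not depend on $k$.
\end{proposition}
\begin{proof}
Let $\bfT=k[B,M,C]$, with $G$ acting trivially on $B$. Map $k[D]$ to $\bfT$ by $D\mapsto M^tBM$. The locus where $M$ has rank $s-j$ and $M^tBM=0$ has codimension
$$
j(n-s+j)+\binom{s-j+1}{2}=\binom{s+1}{2}+j(n-2s+j)+\binom j2.
$$
Since $n\geq2s$, this exceeds $\binom{s+1}2$ when $j>0$. Hence $\bfT/\mfa\bfT$ is a complete intersection, and the open subscheme where $M$ is injective is dense in its spectrum. This open subscheme is a vector bundle over the variety of injective $M$. So $\bfT/\mfa\bfT$ is a domain.

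We apply Lemma \ref{lem:bar}(2). By Proposition \ref{prop:determinantal}, $\bfT^G=k[B,Y]/I_{s+1}(Y)$. By Theorem \ref{thm:FFT}, the ideal $(\bfT\otimes\mfa)^G$ of $k[B]\otimes k[M,C,D]^G$ is generated by the $\sigma_i(CD)$ and the entries of $MC(DC)^jM^t$ with $j\geq1$. Substituting $D=M^tBM$ turns these into $\sigma_i(YB)$ and the entries of $Y(BY)^j$. Therefore
$$
\ov A_s\simeq(\bfT/\mfa\bfT)^G,
$$
which is a domain. The module $\bfT/\mfa\bfT$ is good, and the Koszul complex shows that its multigraded character is independent of $k$. Lemma \ref{lem:good}(3) gives the assertion on the Hilbert function.

Finally, by \eqref{equ:isotropic} the locus where $Y$ has rank $i$ has dimension $\nu+i(n-i)$. This is largest for $i=s$.
\end{proof}

\subsection{Kempf's collapsing}
Let $\mcB$ be the variety of invertible symmetric matrices. Let
$$
\wt N_s\subset\mcY_s\times\mcB
$$
be the zero scheme of $B|_\mcR:\Sym^2\mcR\to\mcO$. It is a nonempty open subset of a vector bundle over $\Gr$, so it is smooth and irreducible of dimension $\nu+rs$. As in \cite{Kem76}, forgetting $R$ is a proper map $\wt N_s\to\Spec A_s$. Its image contains the locus of rank $s$. Proposition \ref{prop:domain} thus gives an inclusion
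$$
A_s\subseteq\wt A_s:=H^0(\wt N_s,\mcO).
$$
Write $\mcL=\det\mcR$. We have $\omega_{\Gr}=\mcL^n$ and $\det(\Sym^2\mcR)=\mcL^{s+1}$. Hence $\omega_{\mcY_s}=\mcL^{n-s-1}$, and adjunction gives
\begin{equation}\label{equ:omega}
\omega_{\wt N_s}\simeq\mcL^{r-s-2}.
\end{equation}

\begin{lemma}\label{lem:vanishing}
Let $m\leq r-s-1$. Then $H^i(\wt N_s,\mcL^m)=0$ for $i>0$, and every section of $\mcL^m$ on $\wt N_s$ extends to $\mcY_s\times\mcB$.
\end{lemma}
\begin{proof}
The Koszul complex resolves $\mcL^m|_{\wt N_s}$ by the bundles $\bigwedge^j(\Sym^2\mcR)\otimes\mcL^m$ on $\mcY_s\times\mcB$. The cohomology of the $j$-th term is $H^i(\Gr,L_j(\mcR))\otimes k[\mcB]$, where
$$
L_j=\textstyle\bigwedge^j(\Sym^2E)\otimes(\det E)^m\otimes\Sym(\Sym^2E^\vee).
$$
The weights of $\Sym^2E$ are nonnegative and add up to $(s+1,\dots,s+1)$. So the weights of $L_j$ have coordinates at most $s+1+m\leq n-s$. By Lemma \ref{lem:bar}(1) and Proposition \ref{prop:window}, the $j$-th term has no cohomology in degrees $i\geq\max(j,1)$. The hypercohomology spectral sequence gives both assertions.
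\end{proof}

\begin{proposition}\label{prop:CM}
The ring $A_s$ is Cohen--Macaulay.
\end{proposition}
\begin{proof}
Put $Q=k[B,Y][1/\det B]$. As $\Spec A_s$ has codimension $c$ in $\Spec Q$, it suffices to show that $A_s$ has projective dimension at most $c$ over $Q$.

By \eqref{equ:omega} and Lemma \ref{lem:vanishing}, $\omega_{\wt N_s}$ has no higher cohomology. Suppose that $\mcO_{\wt N_s}$ has none either. Then Grothendieck duality gives
\begin{equation}\label{equ:duality}
\Ext^i_Q(\wt A_s,Q)\simeq H^{i-c}(\wt N_s,\omega_{\wt N_s})=0\qquad(i\neq c),
\end{equation}
so $\wt A_s$ has projective dimension $c$. If $r>s$, Lemma \ref{lem:vanishing} with $m=0$ supplies this vanishing. Together with Proposition \ref{prop:determinantal} it also shows that $A_s=\wt A_s$, and we are done.

Now let $r=s$. The determinant of $Y:\mcR^\vee\to\mcR$ is a section of $\mcL^2$ on $\mcY_s$. It cuts out a divisor $\Delta\subset\wt N_s$, and we have
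\begin{equation}\label{equ:Delta}
0\lr\mcL^{-2}\lr\mcO_{\wt N_s}\lr\mcO_\Delta\lr0.
\end{equation}
Let $\wt\Delta$ be the scheme of tuples $(R'\subset R,Y,B)$, where $(R,Y,B)\in\wt N_s$ and $R'$ is a hyperplane of $R$ containing the image of $Y$. Locally on the variety of pairs $(R,B)$, the map $\wt\Delta\to\Delta$ is the product of this variety with the collapsing of Proposition \ref{prop:determinantal}, with $(n,s)$ replaced by $(s,s-1)$. Hence it is birational, and $H^i(\Delta,\mcO)=H^i(\wt\Delta,\mcO)$ for all $i$.

Forgetting $R$ maps $\wt\Delta$ to $\wt N_{s-1}$, which belongs to the signature $(s+1,s-1)$ already treated. Let $\mcR'$ be the tautological bundle on $\wt N_{s-1}$ and put $\mcP=\mcR'^\perp/\mcR'$. This bundle has rank $2$. Its determinant is trivial, because $\mcO^n/\mcR'^\perp\simeq\mcR'^\vee$. In the bundle of lines $\mathbb P(\mcP)$, the scheme $\wt\Delta$ is the zero scheme of $B:\mcO(-2)\to\mcO$. This map is nonzero, since $\dim\wt\Delta=\nu+s^2-1<\dim\mathbb P(\mcP)$. So we have an exact sequence
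$$
0\lr\mcO(-2)\lr\mcO_{\mathbb P(\mcP)}\lr\mcO_{\wt\Delta}\lr0.
$$
The only nonzero direct image of $\mcO(-2)$ on $\wt N_{s-1}$ is a trivial line bundle in degree $1$. It follows that $H^i(\Delta,\mcO)=0$ for $i>0$, and that there is an exact sequence of $Q$-modules
\begin{equation}\label{equ:double}
0\lr A_{s-1}\lr H^0(\Delta,\mcO)\lr A_{s-1}\lr0.
\end{equation}

Apply Lemma \ref{lem:vanishing} with $m=-2$ to \eqref{equ:Delta}. We find that $\mcO_{\wt N_s}$ has no higher cohomology, so \eqref{equ:duality} holds. We also find that $\wt A_s\to H^0(\Delta,\mcO)$ is surjective. The functions in its kernel extend to $\mcY_s\times\mcB$, so they lie in $A_s$. The image of $A_s$ is the image of $Q$, which is the first term of \eqref{equ:double}. We obtain
$$
0\lr A_s\lr\wt A_s\lr A_{s-1}\lr0.
$$
The middle term has projective dimension $c$. The last has projective dimension $\nu-(s^2-1)=c+1$. Hence $A_s$ has projective dimension at most $c$.
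\end{proof}

\subsection{The main theorem}
\begin{theorem}\label{thm:universal}
The ring $P/J$ is a domain and is free over $\mbZ[d]$. The ideal generated by $J$ in $P[1/\det B]$ is perfect of grade $c$.
\end{theorem}
\begin{proof}
Give $B$ and $Y$ degree $1$ and give $d$ degree $2$, so that $J$ is homogeneous. Put $\Gamma=(P/J)\otimes k$. Let $d\in k^\times$, and let $R\in\Gr$ be a subspace on which $B$ is nondegenerate. If the columns of $M$ are a basis of $R$, then
$$
Y=d\,M(M^tBM)^{-1}M^t
$$
has image $R$ and satisfies the equations \eqref{equ:J}. Hence $\Gamma$ has a minimal prime $\mfq$, necessarily homogeneous, with $\dim\Gamma/\mfq\geq\nu+rs+1$.

By Proposition \ref{prop:domain}, $\Gamma/d\Gamma=\ov A_s$ is a domain of dimension $\nu+rs$. So $d\notin\mfq$. The quotient $\Gamma/(\mfq,d)$ of $\ov A_s$ has dimension at least $\nu+rs$, so it equals $\ov A_s$. Thus $\mfq\subseteq d\Gamma$, whence $\mfq=d\mfq$ and $\mfq=0$. We conclude that $\Gamma$ is a domain of dimension $\nu+rs+1$ in which $d\neq0$.

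The Hilbert functions of $\Gamma/d\Gamma$ and $\Gamma$ are therefore independent of $k$. Hence $P/(J,d)$ and $P/J$ are free over $\mbZ$, and a homogeneous basis of the former lifts to a $\mbZ[d]$-basis of the latter. Taking $k$ of characteristic zero shows that $J$ is prime of height $c$.

By Proposition \ref{prop:CM}, $\Gamma[1/\det B]$ is Cohen--Macaulay along $d=0$. The locus where it is not Cohen--Macaulay is closed and stable under $(d,B,Y)\mapsto(td,B,tY)$. Letting $t$ tend to $0$ shows that this locus is empty. So $(P/J)[1/\det B]$ is flat over $\mbZ$ with Cohen--Macaulay fibers, hence is Cohen--Macaulay. As $P$ is regular, the ideal is perfect.
\end{proof}

\begin{corollary}\label{cor:specialize}
Let $(S,\mfm)$ be a regular local ring, and let $P[1/\det B]\to S$ be a homomorphism with $JS\subseteq\mfm$.
\begin{enumerate}
\item If $\dim S/JS\leq\dim S-c$, then $S/JS$ is Cohen--Macaulay of dimension $\dim S-c$.
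\item If $\pi\in\mfm$ and $\dim S/(JS,\pi)\leq\dim S-c-1$, then the conclusion of (1) holds and $\pi$ is a nonzerodivisor on $S/JS$.
\end{enumerate}
\end{corollary}
\begin{proof}
The generic perfection theorem \cite[Theorem 3.5]{BV88} says that a perfect module of grade $c$ remains perfect of grade $c$ after a noetherian base change, provided the result is nonzero of grade at least $c$. This gives (1). In (2) the hypothesis of (1) holds, and $\pi$ is part of a system of parameters of $S/JS$.
\end{proof}

\subsection{Fixing the form}
For an invertible symmetric matrix $B$ over $k$, let $N_B$ be the fiber of $\Spec A_s$ over $B$.

\begin{proposition}\label{prop:fixed}
\begin{enumerate}
\item At a point of rank $s$, the tangent space of $N_B$ has dimension $rs$ if $p\neq2$, and $rs+s$ if $p=2$.
\item If $B$ is alternating, then $\dim N_B\geq rs+s$.
\item If $B$ is not alternating, then $N_B$ is Cohen--Macaulay of pure dimension $rs$. It is reduced if and only if $p\neq2$ or $s=0$.
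\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{equ:isotropic}, the locus of rank $i$ is smooth and surjective, of relative dimension $\binom{i+1}2$, over the scheme of $i$-dimensional subspaces $R$ with $B|_R=0$. The tangent space of the latter consists of the maps $\theta:R\to k^n/R$ with $B(\theta x,y)+B(\theta y,x)=0$. These are $\binom{i+1}2$ independent conditions if $p\neq2$, and $\binom i2$ if $p=2$. Taking $i=s$ gives (1).

In a symplectic space of dimension $m\geq2i$, the isotropic subspaces of dimension $i$ form a variety of dimension $g(i,m)=i(m-i)-\binom i2$. This gives (2).

For (3), we claim that the isotropic subspaces of dimension $i\leq s$ form a family of dimension at most
$$
g(i,n-1)=i(n-i)-\tbinom{i+1}2.
$$
For $p\neq2$ this follows from the tangent space. For $p=2$ we have $B(x,x)=\ell(x)^2$ for a linear form $\ell\neq0$. Isotropic subspaces lie in $\ker\ell$, where $B$ is alternating with radical of dimension at most $1$. If the radical is zero, the claim is clear. Otherwise, the subspaces not containing the radical contribute at most $g(i,n-2)+i=g(i,n-1)$. Those containing it contribute $g(i-1,n-2)=g(i,n-1)-(n-2i)$. This proves the claim.

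So the locus of rank $i$ in $N_B$ has dimension at most $i(n-i)$. By Corollary \ref{cor:specialize}(1), applied to the local rings of $k[Y]$, the scheme $N_B$ is Cohen--Macaulay of pure dimension $rs$. The locus of rank $s$ is then dense. Thus $N_B$ is reduced exactly when this locus is generically smooth, and we apply (1).
\end{proof}

\begin{corollary}\label{cor:equations}
Let $p\neq2$ and $n\geq2s$. The variety of symmetric matrices $X$ with $X^2=0$ and rank at most $s$ has defining ideal
$$
\bigl(\sigma_1(X),\dots,\sigma_s(X),\ (X^2)_{ab},\ I_{s+1}(X)\bigr).
$$
The list remains a generating set without $\sigma_2,\dots,\sigma_s$ if and only if $p=0$ or $p>s$.
\end{corollary}
\begin{proof}
The first assertion is Proposition \ref{prop:fixed}(3) for $B=1$. If $p=0$ or $p>s$, Newton's identities eliminate $\sigma_2,\dots,\sigma_s$. Suppose that they can be eliminated for some $0<p\leq s$. For degree reasons, $\sigma_p$ then lies in the ideal $(\sigma_1,(X^2)_{ab})$. Restrict to diagonal matrices. We get $e_p\in(e_1)$ in $k[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2)$, where the $e_i$ are the elementary symmetric functions. In this ring $e_1^p=0$, while
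$$
e_1^{p-1}e_p=(p-1)!\tbinom{2p-1}{p}e_{2p-1}\neq0.
$$
This is a contradiction.
\end{proof}

\section{The invariant ring}\label{sec:invariants}
We now prove Theorem \ref{thm:FFT}. Here $n$ is fixed and $s$ is arbitrary. Let $\mathcal I_s=k[M,C,D]^{\GL_s}$, graded by total degree. Let $\mathcal Q$ be the polynomial ring on symbols $\sigma_i$ of degree $2i$ $(i\geq1)$ and $y^{(j)}_{ab}$ of degree $2j+3$ $(j\geq0,\ 1\leq a\leq b\leq n)$. We must show that
$$
\rho_s:\mathcal Q\lr\mathcal I_s,\qquad\sigma_i\mapsto\sigma_i(CD),\quad y^{(j)}\mapsto MC(DC)^jM^t
$$
is surjective.

\subsection{Changing the dimension}
For $s'\geq s$, padding matrices with zeros defines a restriction map $\mathcal I_{s'}\to\mathcal I_s$. It carries $\rho_{s'}$ to $\rho_s$.

\begin{lemma}\label{lem:restriction}
The restriction map is surjective.
\end{lemma}
\begin{proof}
Let $E'=k^{s'}$ and $G'=\GL(E')$. For a $G'$-module $L$, let $\tau L$ be the sum of the weight spaces whose last $s'-s$ coordinates vanish. The functor $\tau$ is exact, and the projection $L\to\tau L$ is natural and $G$-equivariant. For a partition $\lambda$, it sends $S_\lambda(E')$ to $S_\lambda(E)$ and $S_\lambda(E'^\vee)$ to $S_\lambda(E^\vee)$. These are zero if $\lambda$ has more than $s$ parts.

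Write $M',C',D'$ for the larger matrices. The weights of $k[C']$ are nonpositive, and those of $k[M',D']$ are nonnegative. On each of these two rings, restriction is therefore the projection just defined. So it suffices to prove that
$$
(L_1\otimes L_2)^{G'}\lr(\tau L_1\otimes\tau L_2)^G
$$
is surjective when $L_1$ is filtered by modules $S_\lambda(E'^\vee)$ and $L_2$ by modules $S_\mu(E')$, with $\lambda,\mu$ partitions. By Lemma \ref{lem:good}, both sides are exact along these filtrations. We may thus assume $L_1=S_\lambda(E'^\vee)$ and $L_2=S_\mu(E')$.

The target vanishes unless $\lambda=\mu$ has at most $s$ parts, and in that case both sides have dimension one \cite[II.4.13]{Jan03}. A generator of the source is a nonzero map from the Weyl module $L_1^\vee$ to $L_2$. It is nonzero on the weight space of $\lambda$, since this space generates $L_1^\vee$. This weight space survives the projection, so the generator has nonzero image.
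\end{proof}

\subsection{The stable range}
\begin{lemma}\label{lem:stable}
If $s\geq\nu(m+1)$, then $\rho_s$ is injective in degree $m$.
\end{lemma}
\begin{proof}
It is enough to show that $\sigma_1,\dots,\sigma_m$ and the $y^{(j)}_{ab}$ with $j\leq m$ have algebraically independent images. Take $C=1$ and $D=\mathrm{diag}(z_1,\dots,z_s)$ with distinct $z_l$. The resulting values of $(\sigma_1,\dots,\sigma_m)$ are dense in $k^m$. We show that for each such $D$, the symmetric matrices $y^{(0)},\dots,y^{(m)}$ take all values.

Let $e_1,\dots,e_n$ be the standard basis of $k^n$, and let $v$ run over the $\nu$ vectors $e_a$ and $e_a+e_b$ $(a<b)$. The matrices $vv^t$ form a basis of the symmetric matrices, in every characteristic. Assign $m+1$ columns of $M$ to each $v$. Let the $l$-th column be $t_lv$ if it is assigned to $v$, and let the unassigned columns be zero. The coefficient of $vv^t$ in $y^{(j)}$ is $\sum_lz_l^jt_l^2$, summed over the columns assigned to $v$. The Vandermonde matrix is invertible and every element of $k$ is a square. So these coefficients can be prescribed at will.
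\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FFT}]
In characteristic zero, the classical first fundamental theorem for $\GL_s$ says that the invariants are spanned by complete contractions. A complete contraction is a product of traces $\tr((CD)^j)$ and entries of $MC(DC)^jM^t$. Hence $\rho_s$ is surjective, and
$$
\dim(\mathcal I_s)_m\leq\dim\mathcal Q_m.
$$
Since $k[M,C,D]$ is good, Lemma \ref{lem:good}(3) extends this inequality to every characteristic. By Lemma \ref{lem:stable}, $\rho_s$ is bijective in degree $m$ for large $s$. By Lemma \ref{lem:restriction}, it is surjective in degree $m$ for all $s$.
\end{proof}

\section{Applications to unitary Shimura varieties}
\subsection{Affine charts}
We first remove a redundancy from the wedge condition.

\begin{lemma}\label{lem:Jacobi}
Let $X$ be a square matrix over a ring $S$, and let $d\in S$. Suppose that $X^2=dX$ and $\det(T-X)=T^a(T-d)^b$ with $a\leq b+1$. Then $\bigwedge^{b+1}X=0$.
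\end{lemma}
\begin{proof}
We may assume $a\geq1$. Over $S[[z]]$, the matrix $1+zX$ has determinant $(1+zd)^b$ and inverse $(1+zd)^{-1}(1+z(d-X))$. By Jacobi's identity for complementary minors, a $(b+1)$-minor of $1+zX$ equals $\pm(1+zd)^{b-a+1}$ times an $(a-1)$-minor of $1+z(d-X)$. This is a polynomial of degree at most $b$ in $z$. So its coefficient of $z^{b+1}$, which is the corresponding minor of $X$, vanishes.
\end{proof}

Let $H$ be a free $S$-module of rank $2n$ with a perfect alternating form. A \emph{Lagrangian} is a totally isotropic direct summand of rank $n$. A \emph{$d$-operator} is an endomorphism $\eta$ of $H$ with
$$
\eta^2=d\eta,\qquad\langle\eta x,y\rangle+\langle x,\eta y\rangle=d\langle x,y\rangle.
$$
The \emph{wedge locus} of a Lagrangian $\mcF$ is the closed subscheme of $\Spec S$ over which $\eta\mcF\subseteq\mcF$ and
\begin{equation}\label{equ:wedge}
\det(T-\eta\mid\mcF)=T^r(T-d)^s,\quad\textstyle\bigwedge^{s+1}(\eta\mid\mcF)=0,\quad\bigwedge^{r+1}(\eta-d\mid\mcF)=0.
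\end{equation}
Lemma \ref{lem:Jacobi}, applied to $d-\eta$, shows that the last equation follows from the first. If $r-s\leq1$, so does the middle one.

A \emph{frame} for $\eta$ is a free Lagrangian $\mcG$ with $H=\mcG\oplus\eta\mcG$.

\begin{lemma}\label{lem:chart}
Let $\mcG$ be a frame, with a chosen basis. Then $\eta\mcG$ is Lagrangian, and $B(x,y)=\langle\eta x,y\rangle$ is a perfect symmetric form on $\mcG$. The Lagrangian complements of $\mcG$ correspond bijectively to symmetric matrices $Y$, by
$$
\mcF=\{\eta x+(YB-d)x\mid x\in\mcG\}.
$$
The wedge locus of $\mcF$ is defined by $JS$, for the map $P[1/\det B]\to S$ given by $(d,B,Y)$.
\end{lemma}
\begin{proof}
We have $\langle\eta x,\eta y\rangle=\langle x,(d-\eta)\eta y\rangle=0$, so $\eta\mcG$ is Lagrangian and $B$ is perfect. For $x,y\in\mcG$ we have $\langle\eta x,y\rangle=-\langle x,\eta y\rangle$, so $B$ is symmetric.

Every complement of $\mcG$ has the form $\{\eta x+(X-d)x\}$ for a unique matrix $X$. It is isotropic if and only if $BX$ is symmetric, that is, if and only if $Y=XB^{-1}$ is symmetric. Next,
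$$
\eta\bigl(\eta x+(X-d)x\bigr)=\eta Xx.
$$
So $\mcF$ is stable under $\eta$ if and only if $(X-d)X=0$, and then $\eta$ acts on it by $X$. Since $B$ is invertible, stability and the first two equations of \eqref{equ:wedge} give exactly $JS$.
\end{proof}

\begin{lemma}\label{lem:frame}
Let $(S,\mfm)$ be local with algebraically closed residue field $k$, and let $d\in\mfm$. Let $\mcF\subset H$ be a Lagrangian. Let $\eta$ be a $d$-operator on $H\otimes S'$, for a nonzero quotient $S'$ of $S$, and suppose that $\eta$ has rank $n$ on $H\otimes k$. Then $\eta$ lifts to a $d$-operator on $H$ which has a frame complementary to $\mcF$.
\end{lemma}
\begin{proof}
On $H\otimes k$, the kernel and image of $\eta$ coincide and are Lagrangian. The Lagrangian Grassmannian is irreducible, so some Lagrangian of $H\otimes k$ is transverse both to this kernel and to $\mcF\otimes k$. The Lagrangian complements of a given Lagrangian form an affine space. We may therefore lift it to a Lagrangian complement $\mcG$ of $\mcF$.

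By Nakayama's lemma, $\mcG\otimes S'$ is a frame for $\eta$. Lift $\eta(\mcG\otimes S')$ to a Lagrangian complement $\mcG'$ of $\mcG$, and lift the form $B$ to a symmetric form $\wt B$ on $\mcG$. Let $\wt\eta$ act on $\mcG'$ by $d$, and define $\wt\eta:\mcG\to\mcG'$ by $\langle\wt\eta x,y\rangle=\wt B(x,y)$. This is a $d$-operator lifting $\eta$, with frame $\mcG$.
\end{proof}

\subsection{The wedge local model}
Let $F/F_0$ and $(\Lambda,\phi)$ be as in the introduction, with $\phi$ linear in the first variable. Let $\pi$ be a uniformizer of $F$. Then $\delta=\pi-\ov\pi$ generates the different. Hence
$$
\langle x,y\rangle=\tr_{F/F_0}\bigl(\delta^{-1}\phi(x,y)\bigr)
$$
is a perfect alternating $O_{F_0}$-bilinear form on $\Lambda$. It satisfies
\begin{equation}\label{equ:norm}
\langle\pi x,y\rangle=\langle x,\ov\pi y\rangle,\qquad\langle\pi x,x\rangle=\phi(x,x).
\end{equation}

\begin{definition}\label{def:LM}
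The \emph{wedge local model} $\mbM^\wedge_{(r,s)}$ is the projective $O_F$-scheme whose points in an $O_F$-algebra $S$ are the Lagrangians $\mcF\subset\Lambda\otimes_{O_{F_0}}S$, stable under $\Pi=\pi\otimes1$, such that
\begin{enumerate}
\item (Kottwitz condition) $\det(T-\Pi\mid\mcF)=(T-\pi)^s(T-\ov\pi)^r$;
\item (Wedge condition) $\bigwedge^{s+1}(\Pi-\ov\pi\mid\mcF)=0$ and $\bigwedge^{r+1}(\Pi-\pi\mid\mcF)=0$.
\end{enumerate}
\end{definition}

For odd $p$ one can take $\ov\pi=-\pi$, which gives the definition used in \cite{Luo}. For $r=s$ the wedge condition is automatic by Lemma \ref{lem:Jacobi}, so we get the base change to $O_F$ of the naive local model.

\begin{theorem}\label{thm:LM}
Let $r\geq s\geq1$. Then $\mbM^\wedge_{(r,s)}$ is flat over $O_F$ if and only if $\Lambda$ is not even. In that case it is Cohen--Macaulay, and its special fiber is geometrically reduced if and only if $p\neq2$.
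\end{theorem}
\begin{proof}
We may extend scalars to the completed maximal unramified extension $\breve O$ of $O_F$, with residue field $k$. The endomorphism $\eta=\Pi-\ov\pi$ is a $\delta$-operator, of rank $n$ over $k$. Our scheme is the wedge locus of the universal Lagrangian on the Lagrangian Grassmannian, which is smooth over $\breve O$ of relative dimension $\nu$.

By Lemmas \ref{lem:chart} and \ref{lem:frame} over $k$, the special fiber is covered by open subschemes isomorphic to $N_B$. Here $B$ is the form $\langle\Pi x,y\rangle$ on $(\Lambda/\pi\Lambda)\otimes k$. By \eqref{equ:norm}, it is alternating if and only if $\Lambda$ is even.

The generic fiber is a Grassmannian of dimension $rs$. If $\Lambda$ is even, the special fiber has larger dimension by Proposition \ref{prop:fixed}(2). So the scheme is not flat.

If $\Lambda$ is not even, the special fiber has dimension $rs=\nu-c$ by Proposition \ref{prop:fixed}(3). Let $S$ be the local ring of the Lagrangian Grassmannian at a closed point of $\mbM^\wedge_{(r,s)}$. It is regular of dimension $\nu+1$. By Lemma \ref{lem:frame} with $S'=S$ and Lemma \ref{lem:chart}, the local ring of $\mbM^\wedge_{(r,s)}$ has the form $S/JS$. It is flat and Cohen--Macaulay by Corollary \ref{cor:specialize}(2). The last assertion is part of Proposition \ref{prop:fixed}(3).
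\end{proof}

\subsection{The moduli stack}\label{sec:stack}
Let $\bfF$ be an imaginary quadratic field. Following \cite[\S2]{KR14}, let $\mcM=\mcM_{(r,s)}$ classify triples $(A,\iota,\lambda)$ over $O_\bfF$-schemes. Here $A$ is an abelian scheme of relative dimension $n$, $\iota$ is an action of $O_\bfF$, and $\lambda$ is a principal polarization whose Rosati involution induces conjugation on $O_\bfF$. For all $a\in O_\bfF$ we require
\begin{gather*}
\det(T-\iota(a)\mid\Lie A)=(T-a)^r(T-\ov a)^s,\\
\textstyle\bigwedge^{s+1}(\iota(a)-a\mid\Lie A)=0,\qquad\bigwedge^{r+1}(\iota(a)-\ov a\mid\Lie A)=0.
\end{gather*}
This is a Deligne--Mumford stack. Away from the ramified primes it is smooth of relative dimension $rs$ \cite[Proposition 2.1]{KR14}.

Fix a ramified prime $\mfp$ over $p$. Choose $\pi\in\mfp$ with $O_\bfF=\mbZ[\pi]$. Then $\pi$ is a uniformizer at $\mfp$, and it suffices to impose the conditions above for $a=\pi$. Let $\breve O$ be the completed maximal unramified extension of $O_{\bfF,\mfp}$, with residue field $k$.

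The cohomology $H=H^1_{\mathrm{dR}}(A)$ carries a perfect alternating form, for which the Hodge filtration $\mcF=(\Lie A)^\vee$ is Lagrangian. Write $\Pi=\iota(\pi)^*$. Then $\eta=\Pi-\pi$ is a $d$-operator for $d=\ov\pi-\pi$, and the conditions on $\Lie A$ become \eqref{equ:wedge}. At a $k$-point, $\eta$ has rank $n$, because the Dieudonn\'e module is free over the discrete valuation ring $O_\bfF\otimes W(k)$.

The next statement takes the place of the local model diagram.

\begin{proposition}\label{prop:local-ring}
Let $x\in\mcM(k)$ and $S=\breve O[[t_1,\dots,t_\nu]]$. The completed local ring of $\mcM\otimes\breve O$ at $x$ is isomorphic to $S/JS$, for some homomorphism $P[1/\det B]\to S$.
\end{proposition}
\begin{proof}
Identify $(S,\mfm)$ with the universal deformation ring of the principally polarized abelian variety underlying $x$. Let $\mcF\subset H$ be the Hodge filtration of the universal deformation. Let $I\subseteq\mfm$ be the ideal of the locus to which $\iota(\pi)$ lifts. By rigidity, the lift defines an $O_\bfF$-action compatible with the polarization.

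Put $S'=S/\mfm I$. The kernel of $S'\to S/I$ has square zero, and we give it the trivial divided powers. These are nilpotent, also for $p=2$. Apply Grothendieck--Messing theory \cite[Chapter V]{Mes72}, \cite{MM74} to the artinian quotients of this thickening. The module $H\otimes S'$, with its pairing, depends functorially on the polarized abelian scheme over $S/I$. It therefore carries an action of $O_\bfF$, and $\eta=\Pi-\pi$ is a $d$-operator on it. For an ideal $I''$ between $\mfm I$ and $I$, the endomorphism $\iota(\pi)$ lifts to $S/I''$ if and only if $\eta$ preserves $\mcF$ over $S/I''$.

By Lemma \ref{lem:frame}, $\eta$ lifts to a $d$-operator $\wt\eta$ on $H$ with a frame complementary to $\mcF$. Let $I'$ be the ideal of the locus where $\wt\eta$ preserves $\mcF$. Clearly $I'\subseteq I$. The lifting criterion for $I''=I'+\mfm I$ gives $I\subseteq I'+\mfm I$. So $I=I'$ by Nakayama's lemma. Over $S/I$ we have $\wt\eta=\eta$. Hence the completion of $\mcM$ at $x$ is the wedge locus of $\mcF$ for $\wt\eta$, and Lemma \ref{lem:chart} applies.
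\end{proof}

We prove the following bound in \S\ref{sec:dimension}.

\begin{proposition}\label{prop:dimension}
For $0\leq i\leq s$, the locus in $\mcM\otimes k$ where $\iota(\pi)$ has rank $i$ on $\Lie A$ has dimension at most $i(n-i)$.
\end{proposition}

\begin{theorem}\label{thm:stack}
The stack $\mcM_{(r,s)}$ is Cohen--Macaulay and flat over $\Spec O_\bfF$, of pure relative dimension $rs$. If $s\geq1$, its fiber at a ramified prime $\mfp$ is reduced if and only if $p\neq2$.
\end{theorem}
\begin{proof}
It suffices to work at $\mfp$. By Proposition \ref{prop:dimension}, the special fiber has dimension at most $rs=\nu-c$. The first assertion follows from Proposition \ref{prop:local-ring} and Corollary \ref{cor:specialize}(2).

The special fiber is thus Cohen--Macaulay of pure dimension $rs$, and the locus of rank $s$ is dense in it. By Grothendieck--Messing theory and Lemma \ref{lem:chart}, the tangent space at a point of this locus is that of some $N_B$ at a point of rank $s$. We conclude by Proposition \ref{prop:fixed}(1).
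\end{proof}

A level structure prime to $p$ does not change the completed local rings at $\mfp$. So the theorem also applies to the stacks of \cite[\S5.2]{Luo}.

\subsection{The dimension of the special fiber}\label{sec:dimension}
Let $Z$ be a smooth connected locally closed subvariety of an \'etale chart of $\mcM\otimes k$, on which the rank is $i$. To prove Proposition \ref{prop:dimension}, it suffices to find one point $z\in Z(k)$ with $\dim T_zZ\leq i(n-i)$.

For the moment let $z$ be any point, and write $\mcF\subset H$ for the Hodge filtration at $z$. On $H$ we have $\Pi^2=0$ and $\langle\Pi x,y\rangle=-\langle x,\Pi y\rangle$. The subspace $\ker\Pi=\Pi H$ is Lagrangian. Put $K=\mcF\cap\Pi H$, and choose decompositions
$$
\mcF=U\oplus K,\qquad K=\Pi U\oplus U',\qquad\dim U=i,\quad\dim U'=n-2i.
$$
By rigidity, $Z$ is unramified over the Siegel moduli stack. A tangent vector is therefore determined by its Kodaira--Spencer map $\theta:\mcF\to H/\mcF$. Equivalently, it is determined by the symmetric form $\Theta(x,y)=\langle\theta x,y\rangle$ on $\mcF$.

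Since $Z$ is smooth, a tangent vector extends to a map $\Spec k[[t]]\to Z$. Let $\mbD$ be the contravariant Dieudonn\'e crystal of the resulting abelian scheme, evaluated on $W(k)[[t]]$. We use the Frobenius lift $\sigma(t)=t^p$ and the following standard structures \cite{BBM82}, \cite[\S2]{dJ95}. The module $\mbD$ has a connection $\nabla$, for which the $O_\bfF$-action and the perfect alternating form are horizontal. The quotient $\mbD/p\mbD$ is the de Rham cohomology, with Hodge filtration $\mcF_t$. The Verschiebung $V:\mbD\to\sigma^*\mbD$ is horizontal and $O_\bfF$-linear. It satisfies
\begin{equation}\label{equ:V}
\langle Vx,Vy\rangle=p\langle x,y\rangle,\qquad V(\mbD/p\mbD)=\sigma^*\mcF_t.
\end{equation}

Choose a basis $e_j$ of $\mbD$ with $\nabla_{\partial/\partial t}e_j\in t\mbD$; one gets it from any basis by subtracting $t\nabla_{\partial/\partial t}e_j$. We call the $W(k)$-linear combinations of the $e_j$ \emph{constant}. In this basis the action and the form are constant modulo $t^2$. Modulo $t^2$, the sections of $\mcF_t$ are the vectors $x+tx'$ with $x\in\mcF$ and $x'\equiv\theta x\bmod\mcF$.

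The map $\theta$ commutes with $\Pi$, so $\Theta(\Pi x,y)=-\Theta(x,\Pi y)$. Since $\Pi$ has constant rank on $\mcF_t$, every $x\in K$ extends to a section $x+tx'+\cdots$ of $\mcF_t$ killed by $\Pi$. Then $x'\in\Pi H$, so $\Theta$ vanishes on $K\times K$. Hence $\Theta$ is determined by
$$
\alpha=\Theta|_{U\times U},\qquad\beta(x,y)=\Theta(\Pi x,y)\quad(x,y\in U),\qquad\gamma=\Theta|_{U\times U'}.
$$
Here $\alpha$ is symmetric and $\beta(x,y)=-\beta(y,x)$. Let $\mathcal T$ be the space of all such triples, viewed as symmetric forms on $\mcF$. We have shown that $T_zZ\subseteq\mathcal T$, and
\begin{equation}\label{equ:T}
\dim\mathcal T=\begin{cases}i(n-i)&p\neq2,\\ i(n-i)+i&p=2.\end{cases}
\end{equation}
This settles the case of odd $p$.

Assume from now on that $p=2$. Then $\epsilon=\tr(\pi)/2$ is an integer, and $\xi=\pi-\epsilon$ satisfies $\ov\xi=-\xi$. So $b(x,y)=\langle\xi x,y\rangle$ is a symmetric form on $\mbD$. Put $q(x)=b(x,x)$. Modulo $2$, the function $q$ is additive, and it vanishes on every isotropic $O_\bfF$-stable submodule. In particular there is a unique $f\in H$ with
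$$
q(x)=\langle x,f\rangle^2\qquad(x\in H).
$$
It is orthogonal to $\mcF$ and to $\Pi H$, so $f\in K$. Let $v:H\to\mcF$ be the $\sigma^{-1}$-linear surjection defined by $Vx=1\otimes vx$.

\begin{lemma}\label{lem:second-order}
Let $\mathbf x\in\mbD$ reduce to $x+tx'$ modulo $(2,t^2)$. The coefficient of $t^2$ in $q(\mathbf x)$, taken modulo $2$, is
$$
\bigl(\langle x',f\rangle+\Theta(\xi vx,vx)\bigr)^2.
$$
\end{lemma}
\begin{proof}
Write $\mathbf x=\mathbf x_0+t\mathbf x_1$ with $\mathbf x_0$ constant. Then $q(\mathbf x)\equiv q(\mathbf x_0)+t^2q(\mathbf x_1)$ modulo $2$. The second summand contributes $\langle x',f\rangle^2$.

Expand $V\mathbf x_0=y_0+ty_1+t^2y_2+\cdots$, where the $y_j$ are constant for the basis $1\otimes e_j$ of $\sigma^*\mbD$. Since $V$ is horizontal, $y_1=0$. On $\sigma^*\mbD$ the form $b$ is constant modulo $t^4$. So \eqref{equ:V} gives
$$
2q(\mathbf x_0)=q(V\mathbf x_0)\equiv q(y_0)+2t^2b(y_0,y_2)\pmod{t^3}.
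$$
Hence the coefficient of $t^2$ in $q(\mathbf x_0)$ is the value of $b(y_0,y_2)$ at $t=0$. Modulo $2$, the vector $V\mathbf x_0$ lies in $\sigma^*\mcF_t$. Therefore $y_0=1\otimes vx$, and $y_2\equiv1\otimes\theta vx$ modulo $\sigma^*\mcF$. This gives $b(y_0,y_2)=\langle\xi vx,\theta vx\rangle^2=\Theta(\xi vx,vx)^2$ in $k$.
\end{proof}

\begin{lemma}\label{lem:slope}
If $f\neq0$, then $vf$ is not a nonzero multiple of $f$.
\end{lemma}
\begin{proof}
Let $\mbD_0$ and $\mbD_1$ be the largest direct summands of the Dieudonn\'e module at $z$ on which Frobenius, respectively Verschiebung, is bijective. They are $O_\bfF$-stable and isotropic, and the polarization puts them in perfect duality. If $vf$ is a nonzero multiple of $f$, then $f$ lies in $\bigcap_mv^mH=\mbD_1/2\mbD_1$. But $q$ vanishes on $\mbD_0$, so $f$ is orthogonal to $\mbD_0/2\mbD_0$. Hence $f=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dimension}]
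By \eqref{equ:T} we may assume $p=2$. We need $i$ independent linear forms on $\mathcal T$ which vanish on $T_zZ$. Note that for $\Theta\in\mathcal T$ the form $\Theta(\xi y,y')$ is symmetric. So $y\mapsto\Theta(\xi y,y)$ is additive on $\mcF$. It vanishes on $K$, and on $U$ it equals $\beta(y,y)+\epsilon\alpha(y,y)$.

Suppose first that $f=0$ at every point of $Z$. Since $Z$ is reduced, $q$ then vanishes on $\mbD/2\mbD$ for every arc in $Z$. As $v$ is surjective, Lemma \ref{lem:second-order} gives
$$
\beta(y,y)+\epsilon\alpha(y,y)=0\qquad(y\in U)
$$
for every tangent vector. Letting $y$ run over a basis of $U$ gives $i$ independent conditions.

Otherwise, choose $z$ with $f\neq0$. For $x\in U$, apply Lemma \ref{lem:second-order} to a lift of a section of $\mcF_t$ through $x$. Since $q$ vanishes on $\mcF_t$, the linear form
$$
L_x(\Theta)=\Theta(x,f)+\Theta(\xi vx,vx)
$$
vanishes on $T_zZ$. The map $x\mapsto L_x$ is $k$-linear, because $v$ is $\sigma^{-1}$-linear. It remains to show that it is injective.

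Suppose that $x\neq0$ and $L_x=0$ on $\mathcal T$. Write $f=\Pi e+w$ with $e\in U$ and $w\in U'$. Let $y$ be the component of $vx$ in $U$. Then
$$
L_x=\beta(e,x)+\gamma(x,w)+\beta(y,y)+\epsilon\alpha(y,y).
$$
Varying $\gamma$ gives $w=0$, so $f=\Pi e$ and $e\neq0$. Varying the symmetric form $\beta$ gives $ex=y^2$ in $\Sym^2U$. By unique factorization, $x$ and $y$ are nonzero multiples of $e$. Now $v(\Pi x)=\Pi vx=\Pi y$ shows that $vf$ is a nonzero multiple of $f$. This contradicts Lemma \ref{lem:slope}.
\end{proof}

\begin{thebibliography}{BBM82}
\bibitem[BBM82]{BBM82} P. Berthelot, L. Breen and W. Messing, \emph{Th\'eorie de Dieudonn\'e cristalline II}, Lecture Notes in Math. 930, Springer, 1982.
\bibitem[BH25]{BH25} S. Bijakowski and V. Hernandez, \emph{On the geometry of the Pappas--Rapoport models in the (AR) case}, Pacific J. Math. 334 (2025), 107--142.
\bibitem[Bof91]{Bof91} G. Boffi, \emph{On some plethysms}, Adv. Math. 89 (1991), 107--125.
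\bibitem[BV88]{BV88} W. Bruns and U. Vetter, \emph{Determinantal rings}, Lecture Notes in Math. 1327, Springer, 1988.
\bibitem[dCP76]{dCP76} C. De Concini and C. Procesi, \emph{A characteristic free approach to invariant theory}, Adv. Math. 21 (1976), 330--354.
\bibitem[dJ95]{dJ95} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995), 5--96.
\bibitem[Don90]{Don90} S. Donkin, \emph{The normality of closures of conjugacy classes of matrices}, Invent. Math. 101 (1990), 717--736.
\bibitem[Don92]{Don92} S. Donkin, \emph{Invariants of several matrices}, Invent. Math. 110 (1992), 389--401.
\bibitem[Jan03]{Jan03} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem[Kem76]{Kem76} G. Kempf, \emph{On the collapsing of homogeneous bundles}, Invent. Math. 37 (1976), 229--239.
\bibitem[Kir15]{Kir} D. Kirch, \emph{Construction of a Rapoport--Zink space for $\mathrm{GU}(1,1)$ in the ramified $2$-adic case}, arXiv:1506.05390.
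\bibitem[KP79]{KP79} H. Kraft and C. Procesi, \emph{Closures of conjugacy classes of matrices are normal}, Invent. Math. 53 (1979), 227--247.
\bibitem[KR14]{KR14} S. Kudla and M. Rapoport, \emph{Special cycles on unitary Shimura varieties II: global theory}, J. Reine Angew. Math. 697 (2014), 91--157.
\bibitem[Kut74]{Kut74} R. Kutz, \emph{Cohen--Macaulay rings and ideal theory in rings of invariants of algebraic groups}, Trans. Amer. Math. Soc. 194 (1974), 115--129.
\bibitem[L\H{o}r23]{Lor} A. C. L\H{o}rincz, \emph{Singularities of orthogonal and symplectic determinantal varieties}, arXiv:2311.07549.
\bibitem[Luo26]{Luo} Y. Luo, \emph{Pappas's conjecture on ramified unitary local models}, arXiv:2610.02602.
\bibitem[MM74]{MM74} B. Mazur and W. Messing, \emph{Universal extensions and one dimensional crystalline cohomology}, Lecture Notes in Math. 370, Springer, 1974.
\bibitem[Mes72]{Mes72} W. Messing, \emph{The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}, Lecture Notes in Math. 264, Springer, 1972.
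\bibitem[Pap00]{Pap00} G. Pappas, \emph{On the arithmetic moduli schemes of PEL Shimura varieties}, J. Algebraic Geom. 9 (2000), 577--605.
\bibitem[PR09]{PR09} G. Pappas and M. Rapoport, \emph{Local models in the ramified case. III. Unitary groups}, J. Inst. Math. Jussieu 8 (2009), 507--564.
\bibitem[RZ96]{RZ96} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton Univ. Press, 1996.
\bibitem[Smi11]{Smi11} B. Smithling, \emph{Topological flatness of local models for ramified unitary groups. I. The odd dimensional case}, Adv. Math. 226 (2011), 3160--3190.
\bibitem[Smi14]{Smi14} B. Smithling, \emph{Topological flatness of local models for ramified unitary groups. II. The even dimensional case}, J. Inst. Math. Jussieu 13 (2014), 303--393.
\bibitem[Str87]{Str87} E. Strickland, \emph{On the variety of projectors}, J. Algebra 106 (1987), 135--147.
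\bibitem[Tre23]{Tre} S. Trentin, \emph{On the Rapoport--Zink space for $\mathrm{GU}(2,4)$ over a ramified prime}, arXiv:2309.11290.
\bibitem[Yan24]{Yan} J. Yang, \emph{Wildly ramified unitary local models for special parahorics. The odd dimensional case}, arXiv:2406.16774.
\bibitem[Zub05]{Zub05} A. N. Zubkov, \emph{Invariants of mixed representations of quivers I}, J. Algebra Appl. 4 (2005), 245--285.
\end{thebibliography}

\end{document}
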